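\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tail}{\mathrm{Tail}}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{H\"older continuity of the gradient for the fractional $p$-Laplace equation in the subquadratic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that local weak solutions of
$$(-\Delta_p)^s u=0$$
have H\"older continuous gradients for all $1<p<2$ and all $0<s<1$. This was previously known for globally bounded solutions when $sp>p-1$. For $sp<1$ we show that solutions are $C^{1,sp}$ away from their critical points, and that this exponent cannot be increased. When $s$ is small, depending on $p$ and the dimension, the optimal $C^{1,sp}$ regularity holds at the critical points too. The proof combines volume preserving domain variations with an improvement of flatness.
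\end{abstract}

\noindent Keywords: Fractional $p$-Laplacian, singular nonlocal equations, gradient regularity, domain variations, improvement of flatness.

\noindent\textit{2020 Mathematics Subject Classification: 35B65, 35J75, 35R09.}

\tableofcontents

\section{Introduction}
This paper concerns the interior regularity of solutions of
\begin{equation}\label{maineqn}
(-\Delta_p)^su(x):=\text{P.V.}\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+sp}}\,dy=0,
\end{equation}
the Euler--Lagrange equation of the $W^{s,p}$ seminorm, for $1<p<2$ and $0<s<1$. Garain and Lindgren \cite{GL} proved that solutions are H\"older continuous with every exponent below $\min(sp/(p-1),1)$. The analogy with $p$-harmonic functions suggests that the gradient itself should be H\"older continuous. Zhang \cite{Z} recently confirmed this for globally bounded solutions under the condition $sp>p-1$.

We remove both restrictions, and so settle the $C^{1,\alpha}$ problem in the whole subquadratic range. We also find the optimal exponent for small $s$. It is
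$$\alpha=sp.$$

\subsection{Main results}
The notation is explained in Section \ref{sec:prel}. Throughout, $N\ge2$ and $\Omega\subset\R^N$ is open.

\begin{Theorem}[$C^{1,\alpha}$-regularity]\label{teo:1}
Let $1<p<2$ and $0<s\le\bar s<1$. There is $\alpha_0=\alpha_0(N,p,\bar s)\in(0,1)$ such that every local weak solution $u\in W^{s,p}_{\loc}(\Omega)\cap L^{p-1}_{sp}(\R^N)$ of \eqref{maineqn} in $\Omega$ belongs to $C^{1,\Theta}_{\loc}(\Omega)$, where
$$\Theta=\min(sp,\alpha_0).$$
If $B_{2R}(x_0)\Subset\Omega$, then, with $C=C(N,p,s,\bar s)$,
$$
\|\nabla u\|_{L^\infty(B_{R/2}(x_0))}+R^\Theta[\nabla u]_{C^\Theta(B_{R/2}(x_0))}\le\frac CR\Big(\|u\|_{L^\infty(B_R(x_0))}+\Tail_{p-1,sp}(u;x_0,R)\Big).
$$
\end{Theorem}

\begin{Theorem}[Regularity at noncritical points]\label{teo:2}
Let $1<p<2$, $0<s<1$, and let $u$ be a local weak solution of \eqref{maineqn} in $\Omega$. Then $u$ is locally $C^{1,\beta}$ in the open set $\{x\in\Omega:\nabla u(x)\neq0\}$, for every $\beta\in(0,1)$ with $\beta\le sp$.
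\end{Theorem}

\begin{Theorem}[Sharpness]\label{teo:3}
Let $1<p<2$ and $0<sp<1$. There is a local weak solution $u\in L^\infty(\R^N)$ of \eqref{maineqn} in $B_1$, not constant in $B_1$, with the following property. If $\beta>sp$ and $B\subset B_1$ is a ball in which $u$ is not constant, then $u\notin C^{1,\beta}(B)$.
\end{Theorem}

\begin{Remark}
Theorems \ref{teo:1} and \ref{teo:2} also hold for $N=1$. Indeed, by Fubini's theorem a solution on the line is a solution in the plane that does not depend on $x_2$.
\end{Remark}

\subsection{Comments on the results}
The number $\alpha_0$ stays fixed as $s\to0$. Taking $\bar s=1/2$ in Theorem \ref{teo:1} and using Theorem \ref{teo:3}, we obtain $s_0=s_0(N,p)>0$ such that
\begin{center}
\emph{for $s\le s_0$, the optimal interior regularity for \eqref{maineqn} is exactly $C^{1,sp}$.}
\end{center}
Away from the critical points the same conclusion holds whenever $sp<1$.

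The exponent can be guessed as follows. Near a noncritical point $x_0$, the operator behaves like a linear one of order $sp+2-p$. If $u=u(x_0)$ on a distant set of positive measure, that set acts as a source term with only $p-1$ derivatives. The sum of the two numbers is $1+sp$.

We have not been able to decide whether $C^{1,sp}$ regularity holds at critical points for \emph{all} $s<1/p$. The number $\alpha_0$ comes from a compactness argument, and we do not control it as $\bar s\to1$. Equations with a right-hand side are not treated.

\subsection{Known results}
Local boundedness and H\"older continuity go back to Di Castro, Kuusi and Palatucci \cite{DKP}. Explicit exponents were found in \cite{BLS} for $p\ge2$ and in \cite{GL} for $p<2$. For $p<2$ and all $s$, B\"ogelein, Duzaar, Liao, Molica Bisci and Servadei \cite{BDLMS} reached every exponent below one. Lipschitz continuity was proved with the Ishii--Lions method, by Biswas and Topp \cite{BT} for $sp>p-1$ and by Biswas and Sen \cite{BS} in a range that includes all $p<2$. Sharp moduli of continuity for the inhomogeneous equation with $sp=p-1$ are given in \cite{X}.

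The first $C^{1,\alpha}$ estimate is due to Giovagnoli, Jesus and Silvestre \cite{GJS}, for $2\le p<2/(1-s)$; see \cite{GJ} for right-hand sides. The work closest to ours is that of Zhang \cite{Z}, which gives an unspecified exponent for $1<p<2$, $sp>p-1$ and $u\in L^\infty(\R^N)$. There the condition $sp>p-1$ makes the tails of affine functions finite and gives the linearized operator an order larger than one. To our knowledge, continuity of the gradient was open for $1<p<2$ and $sp\le p-1$, and no optimal exponent for the gradient was known.

Several of our ideas have a history. The alternative between decay of the gradient and closeness to an affine function is classical for the $p$-Laplacian \cite{DB}, and was adapted to \eqref{maineqn} in \cite{GJS}. The linear operator that we obtain by blow-up appears in \cite{Z}. The blow-up scheme follows \cite{RS}, in the spirit of \cite{Sa}. Lemma \ref{lm:max} is Stampacchia's argument \cite{St} together with the nonlocal cross term exploited in \cite{CCV}. Lemma \ref{lm:incr} is an energy counterpart of the doubling argument in \cite{BT}. Localized translations were used for nonlocal minimal surfaces in \cite{CSV}, and rough exterior data were used to limit interior regularity for linear equations in \cite{RS}.

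\subsection{Plan of the paper}
Section \ref{sec:prel} contains notation and auxiliary results. The main obstacle for $p<2$ is that the linearized kernel $|u(x)-u(y)|^{p-2}|x-y|^{-N-sp}$ has no upper bound, so derivatives of $u$ cannot be localized by cutoff functions. In Section \ref{sec:dom} we localize the direction of differentiation instead, by composing $u$ with a flow. The errors then contain only positive powers of $|u(x)-u(y)|$. This shows that either the gradient decays or $u$ is almost affine. Section \ref{sec:flat} treats almost affine solutions. There we estimate only the oscillation of the long-range part of the operator, never its size, which is why no lower bound on $s$ is needed. Theorems \ref{teo:1} and \ref{teo:2} are proved in Section \ref{sec:final}, and Theorem \ref{teo:3} in Section \ref{sec:ex}. The Appendix collects the pointwise inequalities.

\section{Preliminaries}\label{sec:prel}
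\subsection{Notation}
From now on $1<p<2$. We put
$$
J(t)=|t|^{p-2}t,\qquad \K(z)=|z|^{-N-sp},\qquad \sigma=sp+2-p\in(2-p,2),
$$
and, for a function $v$,
$$
Dv=v(x)-v(y),\qquad \delta_hv(x)=v(x+h)-v(x).
$$
Double integrals are taken with respect to $dx\,dy$, over $\R^N\times\R^N$ unless stated otherwise, and the kernels in them are evaluated at $x-y$. We write $B_r=B_r(0)$, and $[v]_{C^\gamma(E)}$ for the H\"older seminorm, with $\gamma=1$ meaning Lipschitz. A number is \emph{dyadic} if it is $2^j$ with $j\in\mathbb Z$.

\subsection{Tail spaces and weak solutions}
The space $L^{p-1}_{sp}(\R^N)$ consists of the functions with $\int|u|^{p-1}(1+|y|)^{-N-sp}dy<\infty$, and
$$
\Tail_{p-1,sp}(u;x_0,R)^{p-1}=R^{sp}\int_{|y-x_0|>R}|u(y)|^{p-1}\K(y-x_0)\,dy .
$$
\begin{Definition}
A function $u\in W^{s,p}_{\loc}(\Omega)\cap L^{p-1}_{sp}(\R^N)$ is a local weak solution of \eqref{maineqn} in $\Omega$, or briefly a solution, if
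$$\iint J(Du)\,D\varphi\,\K=0$$
for every $\varphi\in W^{s,p}(\R^N)$ with compact support in $\Omega$.
\end{Definition}
We mostly work with a tail whose weight has one more power of decay:
$$
\T(u;r)=r^\sigma\int_{|y|>r}\frac{|u(y)-u(0)|^{p-1}}{|y|^{N+sp+1}}\,dy .
$$
If $u$ is a solution and $m,r>0$, so is $v(x)=(u(rx)-u(0))/(mr)$, and $\T(v;\rho)=m^{1-p}\T(u;r\rho)$. If $0\le\theta\le\sigma$ and $|u(y)-u(0)|\le L|y|^{1+\theta}$ for $r\le|y|\le R$, then integration in polar coordinates gives
\begin{equation}\label{tail}
\T(u;r)\le\Big(\frac rR\Big)^\sigma\T(u;R)+C_*(Lr^\theta)^{p-1},\qquad C_*:=\frac{|\mathbb S^{N-1}|}{(2-p)^2}.
\end{equation}

\subsection{Two known results}
The first is \cite[Theorem 1.1]{GL}, combined with the usual covering argument. Note that $\min(sp/(p-1),1)>s$.
\begin{Theorem}\label{teo:GL}
Let $u$ be a solution in $\Omega\Supset B_2$ and let $0<\gamma<\min(sp/(p-1),1)$. Then $u$ is locally bounded and
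$$[u]_{C^\gamma(B_{7/8})}\le C(N,s,p,\gamma)\big(\|u\|_{L^\infty(B_1)}+\Tail_{p-1,sp}(u;0,1)\big).$$
\end{Theorem}
The second is a special case of \cite[Theorem 2.1]{RS}.
\begin{Theorem}\label{teo:RS}
Let $0<\sigma<2$ and let $L$ be the symmetric stable operator with kernel $a(z/|z|)|z|^{-N-\sigma}$, where $a\in L^1(\mathbb S^{N-1})$ is even and $a\ge1$. If $LW=0$ weakly in $\R^N$ and $|W(x)|\le C(1+|x|)^\theta$ for some $\theta<\min(1,\sigma)$, then $W$ is constant.
\end{Theorem}

\subsection{A maximum principle}
\begin{Lemma}\label{lm:max}
Let $0<\varsigma\le1$ and let $V\in C(\overline{B_2})$ satisfy $V\le k_0$ in $B_2\setminus B_1$. Put $\varphi_k=(V-k)_+$, $E_k=\{x\in B_1:V(x)>k\}$ and $M=\int_{B_2}(k_0-V)_+$. Suppose that
\begin{equation}\label{energy}
\iint_{B_2\times B_2}\frac{DV\,D\varphi_k}{|x-y|^{N+\varsigma}}\le a^2|E_k|+b\int_{B_1}\varphi_k\qquad\text{for all }k\ge k_0 .
\end{equation}
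\begin{itemize}
\item[(i)] Then $V\le k_0+C(N,\varsigma)(a+b)$ in $B_2$.
\item[(ii)] If $M>0$ and $b\le c_0M$, where $c_0=4^{-N-1}$, then $V\le k_0+C(N,\varsigma,\theta)\,a\,(a/M)^{1-\theta}$ in $B_2$ for every $\theta\in(0,1)$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $I(k)=\int_{B_1}\varphi_k$, so that $I'(k)=-|E_k|$ a.e. If
\begin{equation}\label{ode}
I(k)\le H|E_k|^{1+\tau}\qquad\text{for all }k\ge k_0,
\end{equation}
with $\tau>0$, then $-I'\ge(I/H)^{1/(1+\tau)}$ and $I(k_0)\le H|B_1|^{1+\tau}$. Hence $I$ vanishes at $k_0+C(N,\tau)H$, and this number bounds $V$.

We have the identity
$$DV\,D\varphi_k=(D\varphi_k)^2+\varphi_k(x)(k-V(y))_++\varphi_k(y)(k-V(x))_+ .$$
Since $\varphi_k=0$ in $B_2\setminus B_1$, the fractional Sobolev inequality with $q=2N/(N-\varsigma)$ and \eqref{energy} give
$$c\|\varphi_k\|_{L^q}^2+2c_0MI(k)\le a^2|E_k|+bI(k).$$
Also $I(k)\le\|\varphi_k\|_{L^q}|E_k|^{1/2+\tau}$ with $\tau=\varsigma/(2N)$. Together these yield \eqref{ode} with $H=C(a+b)$, which proves (i).

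In case (ii) we absorb the term $bI(k)$. We obtain both $I(k)\le Ca|E_k|^{1+\tau}$ and $I(k)\le Ca^2M^{-1}|E_k|$. Their weighted geometric mean is \eqref{ode} with $H=Ca(a/M)^{1-\theta}$ and with $\theta\tau$ in place of $\tau$.
\end{proof}

\section{Domain variations}\label{sec:dom}
In this section $0<s\le\bar s<\gamma\le1$. The constants depend on $N,p,\bar s,\gamma$, but not on $s$.

\subsection{The energy inequality}
Given a unit vector $e$, choose a unit vector $e'\perp e$. Let $\psi\in C_c^\infty(B_{3/4})$ be the product of $e'\cdot x$ and a fixed radial cutoff that equals one in $B_{2/3}$. The field $\Psi=(\partial_{e'}\psi)e-(\partial_e\psi)e'$ is divergence free and equals $e$ in $B_{2/3}$.

For $\xi\in\{0,e\}$ and $0<\delta\le1$, let $\Phi_t$ be the flow of $\xi+\delta\Psi$. It preserves Lebesgue measure. For $0<t\le t_0(N,p)$ we have
$$
\Phi_t(x)=x+t\xi\quad\text{outside }B_1,\qquad \Phi_t(x)=x+t(\xi+\delta e)\quad\text{in }B_{1/2},
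$$
and $|\Phi_t(x)-\Phi_t(y)-(x-y)|\le C\delta t\min(|x-y|,1)$. Therefore
\begin{equation}\label{Q}
Q(x,y):=\frac{\K(\Phi_t(x)-\Phi_t(y))}{\K(x-y)}\qquad\text{satisfies}\qquad|Q-1|\le\frac{C\delta t}{1+|x-y|}\le\frac12 .
\end{equation}

\begin{Lemma}\label{lm:dom}
Let $R\ge2$ and let $u$ be a solution in $B_4$ with $[u]_{C^\gamma(B_4)}\le1$ and $\T(u;1)+\T(u;R)\le10C_*$. Suppose that
$$w:=\frac{u\circ\Phi_t-u}{t}\le k_0\quad\text{in }B_{2R}\setminus B_1,$$
where $k_0\ge0$. Then $V=w$ satisfies \eqref{energy} with $\varsigma=\gamma(2-p)$, $a=C\delta$ and $b=C(\delta+R^{-\sigma})$.
\end{Lemma}
\begin{proof}
Assume $u(0)=0$. Write $u_t=u\circ\Phi_t$, and let $\varphi=(w-k)_+$ in $B_1$ and $\varphi=0$ elsewhere, where $k\ge k_0$. This function is in $C^\gamma(\R^N)$, so it is an admissible test function. We test the equation with $\varphi\circ\Phi_t^{-1}$, change variables, and subtract the equation tested with $\varphi$. The result is $\mathcal I_1+\mathcal I_2=0$, where
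\begin{gather*}
\mathcal I_1=\iint_{B_2\times B_2}\big(QJ(Du_t)-J(Du)\big)D\varphi\,\K,\qquad
\mathcal I_2=2\int_{E_k}\varphi H\,dx,\\
H(x)=\int_{|y|\ge2}\big(QJ(Du_t)-J(Du)\big)\K(x-y)\,dy .
\end{gather*}

\noindent\textbf{Estimate of $\mathcal I_1$.} Put $A=Q^{-1/(p-1)}Du$, $X=tDw$, $Y=A-Du$ and $Z=tD\varphi$. Then
$$QJ(Du_t)-J(Du)=Q\big(J(A+X-Y)-J(A)\big).$$
Moreover $|A|+|X|\le C|x-y|^\gamma$, and $|Y|\le C\delta t|A|$ by \eqref{Q}. Lemma \ref{lm:young} gives
$$
\frac1t\big(QJ(Du_t)-J(Du)\big)D\varphi\ge c\,\frac{Dw\,D\varphi}{|x-y|^{\gamma(2-p)}}-C\delta^2|x-y|^{\gamma p}\,1_{\{D\varphi\ne0\}} .
$$
If $D\varphi\ne0$, then $x$ or $y$ lies in $E_k$. Since $\gamma>\bar s$, we conclude that
$$
\frac{\mathcal I_1}t\ge c\iint_{B_2\times B_2}\frac{Dw\,D\varphi}{|x-y|^{N+\varsigma}}-C\delta^2|E_k| .
$$

\noindent\textbf{Estimate of $\mathcal I_2$.} Fix $x\in E_k$. Take $\zeta\in C_c^\infty(B_{2R})$ with $0\le\zeta\le1$, $\zeta=1$ in $B_{3R/2}$ and $|\nabla\zeta|\le C/R$. Write $H=H_1+H_2$ by inserting $\zeta(y)$ and $1-\zeta(y)$ in the integral.

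For $2\le|y|<2R$ we have $w(x)>w(y)$, and so $J(Du_t)\ge J(Du)$. By \eqref{Q},
$$
H_1(x)\ge-\int_{|y|\ge2}|Q-1|\,|Du|^{p-1}\K(x-y)\,dy\ge-C\delta t\,(1+\T(u;1)).
$$
In the part of $H_2$ that contains $u_t$ we take $y+t\xi$ as a new variable. We also use that $u_t(x)\ge u(x)$, which holds because $k\ge0$. This gives
$$
H_2(x)\ge\int J(Du)\Big[(1-\zeta(y-t\xi))\K(\Phi_t(x)-y)-(1-\zeta(y))\K(x-y)\Big]dy .
$$
The bracket vanishes in $B_R$ and is bounded by $Ct|y|^{-N-sp-1}$. Hence $H_2(x)\ge-CtR^{-\sigma}(1+\T(u;R))$. Altogether $\mathcal I_2\ge-Ct(\delta+R^{-\sigma})\int\varphi$, and \eqref{energy} follows.
\end{proof}

\subsection{Lipschitz regularity}
Lipschitz continuity is known from \cite{BT,BS}, but we need the following form of the estimate.
\begin{prop}\label{prop:lip}
If $u\in C^\gamma(B_4)$ is a solution in $B_4$, then
$$\|\nabla u\|_{L^\infty(B_{1/2})}\le C\Big([u]_{C^\gamma(B_4)}+\T(u;1)^{\frac1{p-1}}\Big).$$
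\end{prop}
\begin{proof}
Normalize so that the expression in parentheses is at most one. Take $\xi=0$, $\delta=1$, $R=2$ and $k_0=0$, so that $w=0$ outside $B_1$. Lemmas \ref{lm:dom} and \ref{lm:max}(i) give $w\le C$. Thus $u(x+te)-u(x)\le Ct$ for $x\in B_{1/2}$, all small $t>0$ and all unit vectors $e$.
\end{proof}

\subsection{Improved gradient bound}
\begin{prop}\label{prop:alt}
There are $c_1\in(0,1/4)$ and $C_1\ge1$, depending on $N,p,\bar s$, with the following property. Let $0<\mu<1$ and $R\ge(c_1\mu)^{-1/(2-p)}$. Let $u$ be a solution in $B_{4R}$ with $|\nabla u|\le1$ in $B_{4R}$ and $\T(u;4R)\le4C_*$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] $|\nabla u|\le1-c_1\mu$ in $B_{1/2}$;
\item[(b)] $|u(x)-u(0)-e\cdot x|\le C_1\mu^{1/(2N)}$ in $B_1$, for some unit vector $e$.
\end{itemize}
\end{prop}
\begin{proof}
Suppose first that $\int_{B_1}(1-\partial_eu)\le\mu$ for some unit vector $e$. Since $|\nabla u-e|^2\le2(1-\partial_eu)\le4$, we get $\int_{B_1}|\nabla u-e|^{2N}\le C\mu$. Morrey's inequality gives (b).

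Otherwise fix any unit vector $e$, and take $\gamma=1$, $\xi=e$, $k_0=1$ and $\delta=4c_1\mu$. Then $w\le1$ in $B_{2R}\setminus B_1$, and \eqref{tail} gives $\T(u;\rho)\le5C_*$ for $\rho\le4R$. Since $R^{-\sigma}\le\delta$, Lemma \ref{lm:dom} yields \eqref{energy} with $a,b\le C\delta$. As $t\to0$,
$$
\int_{B_1}(1-w)\to\int_{B_1}(1-\partial_eu-\delta\Psi\cdot\nabla u)=\int_{B_1}(1-\partial_eu)>\mu .
$$
So $M\ge\mu$ for small $t$. If $c_1$ is small, Lemma \ref{lm:max}(ii) applies with $\theta=1/2$ and gives
$$w\le1+C\delta(\delta/\mu)^{1/2}\le1+\delta/2 .$$
Letting $t\to0$ we find $(1+\delta)\partial_eu\le1+\delta/2$ in $B_{1/2}$, and so $\partial_eu\le1-\delta/4$ there. Since $e$ was arbitrary, (a) holds.
\end{proof}

\section{Flat solutions}\label{sec:flat}
We fix $\bar s,\beta,\nu\in(0,1)$ and consider all $s\in(0,\bar s]$ such that
\begin{equation}\label{param}
\nu<\min(1-\bar s,\,2-p),\qquad\beta+3\nu\le\min(1,\sigma).
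\end{equation}
We put
$$
\gamma=1-\nu,\qquad\alpha=\min(sp,\beta),\qquad\kappa=\tfrac12(1-\bar s)(p-1)(2-p).
$$
Unless stated otherwise, the constants depend on $N,p,\bar s,\beta,\nu$, \emph{but not on $s$}. The goal of this section is the following result.

\begin{Theorem}\label{teo:flat}
There is $c_2\in(0,1)$ with the following property. Let $u$ be a solution in $B_4$, let $e$ be a unit vector, and suppose that
\begin{equation}\label{flat}
u(0)=0,\qquad\T(u;1)\le5C_*,\qquad|\nabla u|\le1\ \text{ and }\ |u-e\cdot x|\le\e\ \text{ in }B_4,
\end{equation}
where $\e=c_2\,\alpha^{\nu/(\kappa\gamma)}$. Then there is a linear function $\ell$ with $|u(x)-\ell(x)|\le C|x|^{1+\alpha}$ in $B_1$. Here $C$ also depends on $s$.
\end{Theorem}
The threshold $\e$ involves only a small power of $\alpha$ when $\nu$ is small. This is what gives the optimal exponent for small $s$.

\subsection{The long-range terms}
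Fix a radial function $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$. Define $\K_r(z)=\chi(z/r)\K(z)$ and
$$
F_r[u](x)=\int(\K-\K_r)(x-y)\,J(u(x)-u(y))\,dy,\qquad S_r[u]=F_{r/2}[u]-F_r[u].
$$
We omit $[u]$ when no confusion can arise. The equation becomes
\begin{equation}\label{split}
\iint J(Du)\,D\varphi\,\K_r=-2\int F_r\,\varphi .
\end{equation}
For affine $\ell$ and $\varphi\in C_c^\infty(\R^N)$ we have $\iint J(D\ell)D\varphi\,\K_r=0$, as one sees by integrating first with $x-y$ fixed. So for smooth $\varphi$ we may replace $J(Du)$ by $J(Du)-J(D\ell)$ in \eqref{split}. If $v(x)=u(x_0+rx)/(mr)$, then
\begin{equation}\label{scale}
F_\rho[v](x)=m^{1-p}r^{\sigma-1}F_{r\rho}[u](x_0+rx).
\end{equation}

\begin{Lemma}\label{lm:level}
Let $B$ be a ball of radius $r$, let $\ell$ be affine with $|\nabla\ell|=1$, and let $[u-\ell]_{C^\gamma(B)}\le\e$. Put $\varrho=\min(\e^{1/\nu},\e r^\gamma)$. Then, for $\tau\in\R$ and $d>0$,
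\begin{gather*}
|\{y\in B:|u(y)-\tau|\le d\}|\le Cr^{N-1}(d+\varrho),\\
\int_B(|u-\tau|+d)^{p-2}\le Cr^{N-1}(r^{p-1}+\varrho\,d^{p-2}).
\end{gather*}
\end{Lemma}
\begin{proof}
Take two points of the sublevel set on a line parallel to $\nabla\ell$. Their distance $t$ satisfies $t\le2d+\e t^\gamma$. Hence $t\le4d$ or $t\le2\e t^\gamma$, and in the latter case $t\le C\varrho$. Fubini's theorem gives the first estimate. By the layer cake formula, the integral is then at most $Cr^{N-1}\int_0^\infty(\min(t,r)+\varrho)(t+d)^{p-3}dt$, which gives the second.
\end{proof}

The next lemma splits the oscillation of $S_r$ into a regular part, linear in the flatness, and a rough part of much higher order.
\begin{Lemma}\label{lm:shell}
Let $\ell$ be affine with $m=|\nabla\ell|>0$, and let $[u-\ell]_{C^\gamma(B_{2r})}\le\e mr^\nu$ with $0<\e\le1$. Then, for $x,x'\in B_r$,
$$
|S_r(x)-S_r(x')|\le C\e\,m^{p-1}r^{\nu-\sigma}|x-x'|^\gamma+C\e^{1/\nu}r^{-sp}|u(x)-u(x')|^{p-1}.
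$$
\end{Lemma}
\begin{proof}
By \eqref{scale} we may take $m=r=1$. The kernel $\K_\circ=\K_1-\K_{1/2}$ is even, supported in $B_1$, and bounded in $C^1$. With $\varrho=\e^{1/\nu}$, write $J=J^{(1)}+J^{(2)}$ as in Lemma \ref{lm:split}, and accordingly $S_1=S^{(1)}+S^{(2)}$.

We use the form $S^{(1)}(x)=\int\K_\circ(z)J^{(1)}(u(x)-u(x+z))\,dz$. When $x$ is replaced by $x'$, the argument of $J^{(1)}$ changes by at most $2\e|x-x'|^\gamma$, because $\ell$ cancels. By Lemmas \ref{lm:split} and \ref{lm:level},
$$
|S^{(1)}(x)-S^{(1)}(x')|\le C\e|x-x'|^\gamma\int_{B_2}(|u(x)-u(y)|+\varrho)^{p-2}dy\le C\e|x-x'|^\gamma .
$$
For the other part we use the form $S^{(2)}(x)=\int\K_\circ(x-y)J^{(2)}(u(x)-u(y))\,dy$. By Lemma \ref{lm:level}, the integrand vanishes outside a set of measure $C\varrho$, and the same is true at $x'$. Hence
$$
|S^{(2)}(x)-S^{(2)}(x')|\le C\varrho\,\big(|u(x)-u(x')|^{p-1}+\varrho^{p-1}|x-x'|\big).
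$$
Since $\varrho^p\le\e$, the lemma follows.
\end{proof}

Where $u$ is not flat, we control the long-range term by means of the equation. The function
$$g_r(\tau)=\int(\K-\K_r)(y)\,J(\tau-u(y))\,dy$$
is increasing. Let $\phi_\rho$ be a standard mollifier supported in $B_\rho$, and define
\begin{equation}\label{dipole}
\varphi_\rho(x)=\phi_\rho(x-3\rho e)-\phi_\rho(x+3\rho e),\qquad\text{so that}\qquad\int|\delta_z\varphi_\rho|\le C\frac{|z|}\rho .
\end{equation}
If $|u-e\cdot x|\le\rho$ in $B_{4\rho}$, then $u\ge\rho$ where $\varphi_\rho>0$ and $u\le-\rho$ where $\varphi_\rho<0$. In this case
\begin{equation}\label{mono}
\int g_r(u)\,\varphi_\rho\ge g_r(\rho)-g_r(-\rho).
\end{equation}

\begin{Lemma}\label{lm:prep}
Let $u$ be a solution in $B_4$ that satisfies \eqref{flat}, with $\e>0$ smaller than a constant. There is $\rho\in[\e^{1/2},1/4]$ such that $v(x)=u(\rho x)/\rho$ satisfies
\begin{equation}\label{H}
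\begin{gathered}
v(0)=0,\qquad\T(v;1)\le6C_*,\qquad[v-e\cdot x]_{C^\gamma(B_2)}\le a,\\
|F_1[v](x)-F_1[v](x')|\le a|x-x'|^\gamma+b|v(x)-v(x')|^{p-1}\quad\text{for }x,x'\in B_1,
\end{gathered}
\end{equation}
with positive numbers $a,b$ such that $a^{1/\nu}+b\le C\e^\kappa$.
\end{Lemma}
\begin{proof}
Let $\ell=e\cdot x$ and $\kappa_0=(1-\bar s)(p-1)$. Choose a dyadic $\rho$ with $\e^{\kappa_0/2}\le\rho<2\e^{\kappa_0/2}$. Then $\rho\ge\e^{1/2}$ and $\rho^{2-p}\le2\e^\kappa$. The bound for $\T(v;1)$ follows from \eqref{tail}.

Put $G(x,\tau)=\int(\K-\K_1)(x-y)J(\tau-u(y))\,dy$. Then $F_1[u](x)=G(x,u(x))$ and $G(0,\cdot)=g_1$. For $x,x'\in B_1$,
\begin{equation}\label{kerlip}
|(\K-\K_1)(x-y)-(\K-\K_1)(x'-y)|\le C|x-x'|(1+|y|)^{-N-sp-1}.
\end{equation}
Hence $|G(x,\tau)-G(x',\tau)|\le C|x-x'|$ for $|\tau|\le1$.

In $B_4$ we have $|D(u-\ell)|\le2\min(\e,|x-y|)$, and therefore
$$|J(Du)-J(D\ell)|\le C\e^{\kappa_0}|x-y|^{\bar s(p-1)}.$$
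We test \eqref{split} with $\varphi_\rho$ and use \eqref{dipole} and \eqref{mono}:
$$
g_1(\rho)-g_1(-\rho)\le\int F_1[u]\,\varphi_\rho+C\rho\le\frac{C\e^{\kappa_0}}{\rho}\int_{B_1}|z|^{\bar s(p-1)+1}\K(z)\,dz+C\rho\le C\rho .
$$
By \eqref{J3}, it follows that $|g_1(\tau)-g_1(\tau')|\le C\rho^{2-p}|\tau-\tau'|^{p-1}$ for $|\tau|,|\tau'|\le\rho$. By \eqref{kerlip} and \eqref{J2}, for $x'\in B_\rho$ the function $G(x',\cdot)-g_1$ is $(p-1)$-H\"older continuous with constant $C\rho$. Thus
\begin{equation}\label{macro}
|F_1[u](x)-F_1[u](x')|\le C|x-x'|+C\e^\kappa|u(x)-u(x')|^{p-1}\qquad\text{for }x,x'\in B_\rho .
\end{equation}

Next, $[u-\ell]_{C^\gamma(B_4)}\le2\e^\nu$, so that $[v-\ell]_{C^\gamma(B_{4/\rho})}\le2(\e/\rho)^\nu\le2\e^{\nu/2}$. Write
$$F_1[v]=\sum_{2\le R\le1/\rho}S_R[v]+F_{1/\rho}[v],$$
the sum being over dyadic $R$. We apply Lemma \ref{lm:shell} to $S_R[v]$ with $2\e^{\nu/2}R^{-\nu}$ in place of $\e$, and we apply \eqref{scale} and \eqref{macro} to the last term. This gives \eqref{H} with $a=C(\e^{\nu/2}+\rho^\sigma)$ and $b=C(\e^{1/2}+\e^\kappa)$. Since $\rho^\sigma\le2\e^\kappa$ and $\kappa\le1/2$, the proof is complete.
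\end{proof}

\subsection{Improved bound for increments}
The following lemma provides the compactness in the blow-up argument. Its gain does not depend on $\e$.
\begin{Lemma}\label{lm:incr}
For $\Lambda\ge1$ there is $\vartheta\in(0,1/2)$, depending also on $\Lambda$, with the following property. Let $R\ge8$ and let $u$ be a solution in $B_{4R}$ with $|\nabla u|\le\Lambda$ there. Let $\ell$ be affine with $|\nabla\ell|=1$ and $[u-\ell]_{C^\gamma(B_{4R})}\le\e$. If $|h|=1$ and $|\delta_hF_R|\le\vartheta\e$ in $B_1$, then
$$|\delta_h(u-\ell)(0)|\le(1-\vartheta)\e .$$
\end{Lemma}
\begin{proof}
We may assume $0<\e\le2(\Lambda+1)$, since otherwise the Lipschitz bound gives the claim. By symmetry it suffices to bound $W=\delta_h(u-\ell)/\e$ from above at the origin. We have $W\le1$ in $B_{4R-1}$, and $W(x)+W(x+h)\le2^\gamma$ in $B_1$. Hence
$$
\int_{B_2}(1-W)\ge\frac12\int_{B_1}\big(2-W(x)-W(x+h)\big)dx\ge(1-2^{-\nu})|B_1| .
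$$
Take $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $\psi(0)=1$, and put $V=W+\omega\psi$. For small $\omega>0$ we still have $M=\int_{B_2}(1-V)_+\ge c$.

For $k\ge1$, let $\varphi=(V-k)_+$ in $B_{4R-1}$ and $\varphi=0$ elsewhere. This function is supported in $B_1$. Subtracting \eqref{split} from its translate gives
$$
\iint\big(J(Du+\e DW)-J(Du)\big)D\varphi\,\K_R\le2\vartheta\e\int\varphi .
$$
We apply Lemma \ref{lm:young} with $A=Du$, $X=\e DV$, $Y=\e\omega D\psi$ and $Z=\e D\varphi$. On $B_2\times B_2$ we have $|A|+|X|\le C|x-y|$ and $\K_R=\K$. Therefore
$$
\iint_{B_2\times B_2}\frac{DV\,D\varphi}{|x-y|^{N+2-p}}\le C\vartheta\int\varphi+C\int_{E_k}\mathcal E(x)\,dx,
$$
where
$$\mathcal E(x)=\int\big(|Du|+\e\omega|D\psi|\big)^{p-2}\omega^2|D\psi|^2\,\K_R(x-y)\,dy .$$
The integrand increases with $|D\psi|$. On the shell $r/2<|x-y|\le r$, with $r<2R$ dyadic, we have $|D\psi|\le C\min(r,1)$. Lemma \ref{lm:level} in $B_r(x)$, with $d=\e\omega\min(r,1)$ and $\varrho\le\e r^\gamma$, gives
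$$
\mathcal E(x)\le C\sum_r\Big(\omega^2\min(r,1)^2r^{-\sigma}+\e^{p-1}\omega^p\min(r,1)^pr^{-\nu-sp}\Big)\le C\omega^p .
$$
The sum is bounded uniformly in $s$ and $R$, because $2-p\le\sigma\le2-p(1-\bar s)$ and $0<\nu<p(1-\bar s)$.

So \eqref{energy} holds with $k_0=1$, $a=C\omega^{p/2}$ and $b=C\vartheta$. For small $\vartheta$, Lemma \ref{lm:max}(ii) with $\theta=(p-1)/p$ gives
$$W(0)+\omega=V(0)\le1+C\omega^{(p+1)/2}.$$
Since $p>1$, we can fix $\omega$ so small that $W(0)\le1-\omega/2$. We then take $\vartheta\le\omega/2$.
\end{proof}

\subsection{Improvement of flatness}
We measure flatness relative to the current slope. This matters for small $s$, when the slope can change by a large factor over many scales.

\begin{prop}\label{prop:flat}
There is $\eta\in(0,1)$ with the following property. Let $u$ be a solution in $B_4$ that satisfies \eqref{H} in place of $v$. Let $A_1,A_2\in(0,\eta]$ satisfy
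\begin{equation}\label{A12}
a\le\eta A_1,\qquad b+A_1^{1/\nu}+\frac{A_2^{1/\nu}}{\alpha}\le\eta A_2,
\end{equation}
and put $\pi(r)=A_1r^\beta+A_2r^\alpha$. Then for every dyadic $r\le1$ there is a linear function $\ell_r$, with $\ell_1=e\cdot x$ and $m_r:=|\nabla\ell_r|>0$, such that
\begin{equation}\label{good}
[u-\ell_r]_{C^\gamma(B_{2r})}\le\pi(r)\,m_r\,r^\nu .
\end{equation}
\end{prop}
\begin{proof}
We begin with two observations. For $r\ge\eta$, \eqref{good} holds with $\ell_r=e\cdot x$, since $a\le\eta A_1\le A_1r^{\beta+\nu}$. Also, if \eqref{good} holds at $r$ and at $2r$, and $\eta$ is small, the triangle inequality gives
\begin{equation}\label{slopes}
|\nabla\ell_r-\nabla\ell_{2r}|\le C\pi(r)\min(m_r,m_{2r}).
\end{equation}

Suppose that the statement is false. Then there are $\eta_n\to0$, parameters $s_n$ as in \eqref{param}, and solutions $u_n$ for which it fails. Let $r_n<\eta_n$ be the largest dyadic number for which no $\ell_r$ exists. We take $n$ large and often omit it from the notation. The rest of the proof has four steps.

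\medskip\noindent\textbf{Step 1: Blow-up.} Put $r=r_n$, $m=m_{2r}$ and $\e=\pi(r)\le2\eta$. After a rotation, $\ell_{2r}=mx_1$. Define
$$v(x)=\frac{u(rx)}{mr},\qquad w=\frac{v-x_1}{\e}.$$
For dyadic $R\in[2,1/r]$ let $\tilde\ell_R=\ell_{Rr}/m$. Since $\alpha\le\beta$, we have $\pi(Rr)\le\e R^\beta$. By \eqref{slopes} and \eqref{good},
\begin{equation}\label{drift}
R^{-\nu}\le|\nabla\tilde\ell_R|\le R^\nu,\qquad[v-\tilde\ell_R]_{C^\gamma(B_{2R})}\le\pi(Rr)|\nabla\tilde\ell_R|R^\nu .
\end{equation}
The choice $R=1/r$ shows that $m\ge r^\nu$. Summing \eqref{slopes} gives $|\nabla\tilde\ell_R-e_1|\le C\e R^{\beta+\nu}$. Therefore
\begin{equation}\label{growth}
w(0)=0,\qquad[w]_{C^\gamma(B_{2R})}\le CR^{\beta+2\nu}.
\end{equation}
From \eqref{drift} we also get $[v]_{C^\gamma(B_{2R})}\le CR^{2\nu}$, and so $|v(y)|\le C|y|^{1+\nu}$ for $1\le|y|\le1/r$. Moreover $\T(v;1/r)=m^{1-p}\T(u;1)\le Cr^{-\nu}$. Hence $\T(v;R)\le CR^\nu$ by \eqref{tail}. Proposition \ref{prop:lip}, rescaled, now shows that for each fixed $R$ and all large $n$,
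\begin{equation}\label{lip}
|\nabla v_n|\le C(R)\quad\text{in }B_R .
\end{equation}
Along a subsequence, $s_n\to s_\infty\in[0,\bar s]$ and $w_n\to w_\infty$ locally uniformly. The limit satisfies \eqref{growth} for all dyadic $R\ge2$.

\medskip\noindent\textbf{Step 2: The long-range terms.} We claim that for dyadic $R\in[2,1/r]$ and $x,x'\in B_R$,
\begin{equation}\label{far}
|F_R[v](x)-F_R[v](x')|\le C\e\Big(R^{-\nu}|x-x'|^\gamma+\eta\,|v(x)-v(x')|^{p-1}\Big).
\end{equation}
Write $F_R[v]=\sum_{R<R'\le1/r}S_{R'}[v]+F_{1/r}[v]$, with $R'$ dyadic. We apply Lemma \ref{lm:shell} to each $S_{R'}[v]$, using \eqref{drift}. By \eqref{param}, the coefficients of $|x-x'|^\gamma$ add up to at most
$$C\e\sum_{R'>R}(R')^{\beta+2\nu-\sigma}\le C\e R^{-\nu}.$$
Since $\alpha\le sp$, the coefficients of $|v(x)-v(x')|^{p-1}$ add up to at most
$$
Cr^\alpha\sum_{\varrho\le1\text{ dyadic}}\pi(\varrho)^{1/\nu}\varrho^{-\alpha}\le Cr^\alpha\Big(A_1^{1/\nu}+\frac{A_2^{1/\nu}}\alpha\Big)\le C\eta\e ,
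$$
where we used $1/\nu\ge2$ and \eqref{A12}. For $F_{1/r}[v]$, by \eqref{H} and \eqref{scale}, the two coefficients are
$$
a\,m^{1-p}r^{\sigma-\nu}\le A_1r^{\beta+\nu}\le\e R^{-\nu}\qquad\text{and}\qquad b\,r^{sp}\le\eta\e .
$$
This proves \eqref{far}.

\medskip\noindent\textbf{Step 3: Convergence in $C^\gamma(B_2)$.} For $2\le\rho\le3$ define
$$
\Sigma(\rho)=\lim_{h_0\to0}\,\limsup_{n\to\infty}\,\sup\Big\{\frac{|w_n(x)-w_n(x')|}{|x-x'|^\gamma}:x,x'\in B_\rho,\ 0<|x-x'|\le h_0\Big\}.
$$
This is finite by \eqref{growth}. Let $\Lambda\ge1$ be the bound in \eqref{lip} for $R=4$, and let $\vartheta$ be given by Lemma \ref{lm:incr}. We claim that
\begin{equation}\label{Sigma}
\Sigma(\rho')\le(1-\vartheta)\Sigma(\rho)\qquad\text{for }2\le\rho'<\rho\le3 .
\end{equation}
Take $\Sigma'>\Sigma(\rho)$. Choose a dyadic $\varrho<(\rho-\rho')/4$ such that $[w_n]_{C^\gamma(B_{4\varrho}(x_0))}\le\Sigma'$ for all $x_0\in B_{\rho'}$ and all large $n$. Write $F_\varrho[v]$ as $F_4[v]$ plus the terms $S_{r'}[v]$ with $r'\in(\varrho,4]$ dyadic. We estimate the first by \eqref{far}. We estimate the others by Lemma \ref{lm:shell} in balls centered at $x_0$, with $\ell=x_1$, using \eqref{growth}. In view of \eqref{lip} and $\gamma\ge p-1$, we obtain for large $n$
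$$
|F_\varrho[v](x)-F_\varrho[v](x')|\le C(\varrho)\,\e\,|x-x'|^{p-1}\qquad\text{for }x,x'\in B_\varrho(x_0).
$$
For $0<|h|\le\varrho/8$, set $\hat v(x)=v(x_0+|h|x)/|h|$, $R=\varrho/|h|$ and $\hat\e=\e\Sigma'|h|^{-\nu}$. Then $[\hat v-x_1]_{C^\gamma(B_{4R})}\le\hat\e$. By \eqref{scale},
$$|\delta_{h/|h|}F_R[\hat v]|\le C(\varrho)\,\e\,|h|^{sp}\le\vartheta\hat\e\quad\text{in }B_1,$$
provided $|h|^\nu\le\vartheta\Sigma'/C(\varrho)$. This condition does not involve $n$. Lemma \ref{lm:incr} gives $|\delta_hw_n(x_0)|\le(1-\vartheta)\Sigma'|h|^\gamma$, which proves \eqref{Sigma}.

Applying \eqref{Sigma} along arbitrarily long chains of radii in $[2,3]$ shows that $\Sigma(2)=0$. Together with uniform convergence, this yields $[w_n-w_\infty]_{C^\gamma(B_2)}\to0$.

\medskip\noindent\textbf{Step 4: The limit is linear.} Fix $\varphi\in C_c^\infty(\R^N)$, $h\in\R^N$ and a large dyadic $R$. Test \eqref{split} for $v_n$ with $\delta_{-h}\varphi$. With $z=x-y$, \eqref{far} and \eqref{lip} give
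$$
\Big|\iint\frac{J(z_1+\e_nDw_n)-J(z_1)}{\e_n}\,D(\delta_{-h}\varphi)\,\K_R\Big|\le C(\varphi,h)R^{-\nu}+C(\varphi,h,R)\,\eta_n .
$$
The integrand is supported in a fixed bounded set. By \eqref{J2} and \eqref{growth}, it is dominated by a multiple of $|z_1|^{p-2}|z|^{\gamma+1-N-\bar sp}$. This is integrable near $z=0$, because $p>1$ and $\nu<p(1-\bar s)$. We let $n\to\infty$ and move the difference onto $w_\infty$. For $W=\delta_hw_\infty$ we find
$$
\Big|\iint DW\,D\varphi\;\chi(z/R)\frac{|z_1|^{p-2}}{|z|^{N+s_\infty p}}\Big|\le C(\varphi,h)R^{-\nu}.
$$
By \eqref{growth}, $|W(x)|\le C(h)(1+|x|)^{\beta+2\nu}$. By \eqref{param}, $\beta+2\nu<\min(1,\sigma_\infty)$, where $\sigma_\infty=s_\infty p+2-p\in(0,2)$. So we may let $R\to\infty$. Thus $W$ solves the equation of Theorem \ref{teo:RS}, with order $\sigma_\infty$ and $a(\theta)=|\theta_1|^{p-2}$. Hence $\delta_hw_\infty$ is constant for every $h$, and $w_\infty$ is linear.

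By Step 3, $[v_n-x_1-\e_nw_\infty]_{C^\gamma(B_2)}=o(\e_n)$. So for large $n$, \eqref{good} holds at $r=r_n$ with $\ell_r=m(x_1+\e_nw_\infty)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:flat}]
Let $v,\rho,a,b$ be given by Lemma \ref{lm:prep}, and put $A_1=a/\eta$. Then $b+A_1^{1/\nu}\le C'\e^\kappa$ for a constant $C'$. Put $A_2=2C'\e^\kappa/\eta$. Since $\e^{\kappa\gamma/\nu}=c_2^{\kappa\gamma/\nu}\alpha$, a small $c_2$ ensures that $A_1,A_2\le\eta$ and $A_2^{\gamma/\nu}\le\eta\alpha/2$. As $1/\nu=1+\gamma/\nu$, \eqref{A12} holds, and Proposition \ref{prop:flat} applies to $v$.

We have $\pi(r)\le2r^\alpha$. By \eqref{slopes}, $m_r\le e^{C/\alpha}$ for all $r$. Hence $\ell_r$ converges to a linear function $\ell$, with $|\nabla\ell_r-\nabla\ell|\le C(\alpha)r^\alpha$. Then \eqref{good} gives $|v-\ell|\le C(\alpha)|x|^{1+\alpha}$ in $B_1$. In particular $|\nabla\ell|\le1$. Scaling back gives the estimate for $u$ in $B_\rho$. For $\rho\le|x|<1$ we use $|u-\ell|\le2|x|$ and $\rho\ge\e^{1/2}$.
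\end{proof}

\section{Final gradient regularity}\label{sec:final}
We start with a pointwise version of Theorem \ref{teo:1} for normalized solutions.

\begin{Theorem}\label{teo:norm}
Let $0<s\le\bar s<1$. There is $\alpha_0=\alpha_0(N,p,\bar s)\in(0,1)$ with the following property. Let $u$ be a solution in $B_1$ with
\begin{equation}\label{norm}
u(0)=0,\qquad|\nabla u|\le1\ \text{ in }B_1,\qquad\T(u;1)\le4C_* .
\end{equation}
Then there is a linear function $\ell$ with $|u-\ell|\le C|x|^{1+\Theta}$ in $B_1$, where $\Theta=\min(sp,\alpha_0)$ and $C=C(N,p,s,\bar s)$.
\end{Theorem}
\begin{proof}
\textbf{Step 1: Choice of the parameters.} Let $\beta=(2-p)/2$. Choose $\nu=\nu(N,p,\bar s)$ so small that
$$
\nu<1-\bar s,\qquad3\nu\le\frac{2-p}2,\qquad\frac{4N\nu}{\kappa\gamma}\le\frac12 .
$$
This is possible because $\kappa$ does not depend on $\nu$. Then \eqref{param} holds for all $s\le\bar s$. Let $\e=c_2\alpha^{\nu/(\kappa\gamma)}$ as in Theorem \ref{teo:flat}. With $c_1,C_1$ from Proposition \ref{prop:alt}, put
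$$
\mu=\Big(\frac\e{4C_1}\Big)^{2N},\qquad R=(c_1\mu)^{-\frac1{2-p}},\qquad\lambda=\frac1{8R}.
$$
Then $\lambda^\sigma\le c_1\mu\le1/4$ and $\log(1/\lambda)\le C/\mu$. By the choice of $\nu$,
$$\frac{c_1\mu}{\log(1/\lambda)}\ge c\mu^2\ge c_3\,\alpha^{1/2},\qquad c_3=c_3(N,p,\bar s)>0 .$$
Define $\alpha_0=\min(\beta,c_3^2)$. Then $\Theta=\min(\alpha,c_3^2)\le c_3\alpha^{1/2}$, and consequently
$$\lambda^\Theta\ge1-c_1\mu\ge1/2 .$$

\noindent\textbf{Step 2: Iteration.} Let $u_j(x)=\lambda^{-j(1+\Theta)}u(\lambda^jx)$. Suppose that $u_j$ satisfies \eqref{norm}, and apply Proposition \ref{prop:alt} to $4R\,u_j(x/(4R))$. If (a) holds, then $|\nabla u_{j+1}|\le\lambda^{-\Theta}(1-c_1\mu)\le1$ in $B_1$. By \eqref{tail},
$$\T(u_{j+1};1)\le2\,\T(u_j;\lambda)\le2(4C_*\lambda^\sigma+C_*)\le4C_* .$$
So $u_{j+1}$ satisfies \eqref{norm} as well. If (a) holds for every $j$, the theorem follows with $\ell=0$.

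Otherwise let $j$ be the first index for which (a) fails. By (b) and \eqref{tail}, the function $16R\,u_j(x/(16R))$ satisfies \eqref{flat}. Theorem \ref{teo:flat} gives a linear function $\ell_j$ with $|u_j-\ell_j|\le C|x|^{1+\Theta}$ in $B_{1/(16R)}$. Since $|\nabla\ell_j|\le1$, the same holds in $B_1$ with a larger $C$. With $\ell=\lambda^{j\Theta}\ell_j$, this is the desired estimate in $B_{\lambda^j}$. Finally, if $\lambda^{i+1}\le|x|<\lambda^i$ with $i<j$, then
$$|u(x)-\ell(x)|\le2\lambda^{i\Theta}|x|\le4|x|^{1+\Theta}. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:1}]
By scaling we may assume $x_0=0$, $R=1$ and $\|u\|_{L^\infty(B_1)}+\Tail_{p-1,sp}(u;0,1)\le1$. Theorem \ref{teo:GL} bounds $[u]_{C^\gamma(B_{7/8})}$ for some $\gamma=\gamma(s,p)>s$. Proposition \ref{prop:lip}, used in small balls and with $s$ in place of $\bar s$, then gives $|\nabla u|\le C$ in $B_{3/4}$.

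For $z\in B_{1/2}$ and a large constant $C'$, the function $(u(z+x/4)-u(z))/C'$ satisfies \eqref{norm}. By Theorem \ref{teo:norm}, $u$ is differentiable at $z$ and
$$|u(x)-u(z)-\nabla u(z)\cdot(x-z)|\le C|x-z|^{1+\Theta}\qquad\text{for }|x-z|<1/4 .$$
Let $z,z'\in B_{1/2}$ with $|z-z'|<1/8$. Comparing the two expansions on $B_{|z-z'|}(z)$ gives $|\nabla u(z)-\nabla u(z')|\le C|z-z'|^\Theta$. For $|z-z'|\ge1/8$ the gradient bound suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:2}]
Take $\bar s=s$. Since $\beta<\min(1,\sigma)$, \eqref{param} holds for a small $\nu$, and $\alpha=\beta$. By Theorem \ref{teo:1}, $u\in C^1(\Omega)$. Let $\nabla u(x_0)\ne0$ and $e=\nabla u(x_0)/|\nabla u(x_0)|$. For small $r$ and $z\in B_r(x_0)$, put
$$v(x)=\frac{u(z+rx)-u(z)}{mr},\qquad m=\sup_{B_{5r}(x_0)}|\nabla u| .$$
Then $|\nabla v|\le1$ in $B_4$. As $r\to0$, $v\to e\cdot x$ uniformly in $B_4$, uniformly with respect to $z$. Since $|\nabla u|\le2m$ in a fixed ball around $x_0$, \eqref{tail} gives $\T(v;1)\le2C_*+o(1)$. So for some $r>0$, Theorem \ref{teo:flat} applies for every $z\in B_r(x_0)$. We conclude by comparing expansions as in the previous proof.
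\end{proof}

\section{Sharpness of the exponent}\label{sec:ex}
\begin{proof}[Proof of Theorem \ref{teo:3}]
\textbf{Step 1: The solution.} Let $q_1,q_2,\dots$ be the rational numbers in $[-2,2]$. Put $u_0=x_1$ in $B_2$ and $u_0=q_j$ in $B_{j+2}\setminus B_{j+1}$. Since $u_0\in W^{s,p}(B_2)\cap L^\infty(\R^N)$, the Dirichlet problem in $B_1$ with exterior datum $u_0$ has a weak solution $u$, by \cite[Proposition 2.12]{BLS}. Testing with $(\pm u-2)_+$ shows that $|u|\le2$.

If $u$ were equal to a constant $c$ in $B_1$, the equation would give
$$\int_{|y|>1}J(c-u_0(y))\,\K(x-y)\,dy=0\qquad\text{for all }x\in B_1 .$$
But the integral is unbounded as $x$ approaches a point of $\partial B_1$ whose first coordinate differs from $c$. So $u$ is not constant in $B_1$.

\medskip\noindent\textbf{Step 2: The contradiction.} Suppose that $u\in C^{1,\beta}(B)$ with $\beta>sp$, and that $u$ is not constant in $B$. We may decrease $\beta$ so that $\beta<\min(1,\sigma)$. Fix $\nu$ as in \eqref{param}, with $\bar s=s$. There is a point of $B$ at which $\nabla u\ne0$ and $u$ is rational. After translating, and then subtracting and dividing by constants, we may assume that this point is the origin, that $u(0)=0$, and that $\nabla u(0)=e$ is a unit vector. By construction, $u=0$ on an annulus $E$ at positive distance from the origin.

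Below, the constants may depend on $u$. With $\ell=e\cdot x$, for small $r$ we have $|\nabla(u-\ell)|\le Cr^\beta$ in $B_{2r}$, and so $[u-\ell]_{C^\gamma(B_{2r})}\le Cr^{\beta+\nu}$. Let $\rho\ll r_0$ be small dyadic numbers, with $r_0<\mathrm{dist}(0,E)$. With $\varphi_\rho$ as in \eqref{dipole},
\begin{equation}\label{three}
\int F_{r_0}\varphi_\rho=\int F_{4\rho}\,\varphi_\rho-\sum_{4\rho<r\le r_0}\int S_r\,\varphi_\rho ,
\end{equation}
where $r$ is dyadic. By \eqref{split}, \eqref{J2} and \eqref{dipole},
$$
\Big|\int F_{4\rho}\,\varphi_\rho\Big|\le C\int_{B_{4\rho}}|e\cdot z|^{p-2}\,\rho^\beta|z|\,\frac{|z|}\rho\,\K(z)\,dz\le C\rho^{p-1+\beta-sp}.
$$
Since $\int\varphi_\rho=0$, Lemma \ref{lm:shell} bounds the sum in \eqref{three} by
$$
C\sum_{4\rho<r\le r_0}\Big(r^{\beta+\nu-\sigma}\rho^\gamma+r^{\beta/\nu-sp}\rho^{p-1}\Big)\le C\rho^{p-1+\beta-sp}+Cr_0^{\beta/\nu-sp}\rho^{p-1}.
$$
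On the other hand, $u$ is bounded, so $|F_{r_0}(x)-g_{r_0}(u(x))|\le C(r_0)|x|$, as in \eqref{kerlip}. We use \eqref{mono} and keep only the contribution of $E$:
$$
\int F_{r_0}\varphi_\rho\ge g_{r_0}(\rho)-g_{r_0}(-\rho)-C(r_0)\rho\ge2\rho^{p-1}\int_E\K-C(r_0)\rho .
$$
Insert these estimates in \eqref{three}, divide by $\rho^{p-1}$ and let $\rho\to0$. Since $\beta>sp$ and $p<2$, we get
$$2\int_E\K\le Cr_0^{\beta/\nu-sp},$$
with $C$ independent of $r_0$. This is false for small $r_0$.
\end{proof}

\appendix
\section{Useful inequalities}
All constants here depend only on $p\in(1,2)$. It is well known that $J(A+t)-J(A)$ has the sign of $t$ and that
\begin{equation}\label{J1}
c(|A|+|t|)^{p-2}|t|\le|J(A+t)-J(A)|\le C(|A|+|t|)^{p-2}|t| .
\end{equation}
In particular,
\begin{equation}\label{J2}
|J(A+t)-J(A)|\le C\min\big(|t|^{p-1},|A|^{p-2}|t|\big).
\end{equation}
For $|\tau|,|\tau'|\le\rho$ and $t\in\R$ we also have
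\begin{equation}\label{J3}
|J(\tau-t)-J(\tau'-t)|\le C\rho^{1-p}\big(J(\rho-t)-J(-\rho-t)\big)|\tau-\tau'|^{p-1}.
\end{equation}
Indeed, $J(\rho-t)-J(-\rho-t)\ge c\rho(\rho+|t|)^{p-2}$ by \eqref{J1}. One then uses the first bound in \eqref{J2} if $|t|\le2\rho$, and the second if $|t|>2\rho$.

\begin{Lemma}\label{lm:young}
Let $A,X,Y\in\R$ and $Z=\theta X$ with $0\le\theta\le1$. Then
$$
\big(J(A+X-Y)-J(A)\big)Z\ge c(|A|+|X|)^{p-2}XZ-C(|A|+|Y|)^{p-2}Y^2\,1_{\{Z\ne0\}} .
$$
\end{Lemma}
\begin{proof}
If $|X|\ge2|Y|$, then $X-Y$ has the sign of $X$ and is comparable to it, so \eqref{J1} gives the claim. Suppose $|X|<2|Y|$. The function $t\mapsto(|A|+t)^{p-2}t$ is increasing for $t\ge0$. Hence both $(|A|+|X|)^{p-2}XZ$ and the absolute value of the left-hand side are at most $C(|A|+|Y|)^{p-2}Y^21_{\{Z\neq0\}}$.
\end{proof}

\begin{Lemma}\label{lm:split}
For $\varrho>0$ let $J^{(1)}(t)=\max(|t|,\varrho)^{p-2}t$ and $J^{(2)}=J-J^{(1)}$. Then $J^{(2)}$ vanishes outside $[-\varrho,\varrho]$, $|J^{(2)}|\le\varrho^{p-1}$, and
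$$
|J^{(1)}(t)-J^{(1)}(t')|\le C(|t|+\varrho)^{p-2}|t-t'|,\qquad|J^{(2)}(t)-J^{(2)}(t')|\le C|t-t'|^{p-1}.
$$
\end{Lemma}
\begin{proof}
The first two claims are clear. The derivative of $J^{(1)}$ lies between $0$ and $\min(\varrho^{p-2},J'/(p-1))$ a.e. So the other two follow from \eqref{J2}.
\end{proof}

\end{document}
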